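\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Mp}{\mathbb M_+}
\newcommand{\KK}{\mathbb K}
\newcommand{\I}{\mathrm I}
\newcommand{\En}{\mathcal I}
\newcommand{\Cc}{\mathcal C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Strong local minimality in nonlinear elasticity]{Necessary and sufficient conditions for strong local minimality in nonlinear elasticity}
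\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ball conjectured that an equilibrium with positive second variation is a strong local minimiser if the energy is strictly quasiconvex in the interior and at the free boundary. The known proofs need an energy that is finite on all matrices, and so exclude nonlinear elasticity. We prove the sufficiency theorem under the constraint $\det\nabla u>0$, in every dimension, for mixed boundary conditions and for bodies with edges and corners. For an arbitrary stored energy, minimality holds among deformations whose gradients lie in any given compact set of orientation-preserving matrices. For stored energies comparable to $|F|^p+|\cof F|^p/(\det F)^{p-1}$, $p>d$, it holds with no restriction on the competitors, and the equilibrium lies in a potential well. Away from the junction of the clamped and free boundaries, the conditions are also necessary for the inequality obtained.
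\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When is an equilibrium of an elastic body stable against disturbances that are small in amplitude but not in strain? In the Calculus of Variations, this is the question of extending the sufficiency theorem of Weierstrass to vector-valued maps of several variables.

Two necessary conditions replace the classical excess condition. The first is quasiconvexity in the interior \cite{Meyers}. The second is quasiconvexity at the boundary, which Ball and Marsden \cite{BM} introduced in their study of elastic stability. Ball \cite{B98} conjectured that strict forms of these conditions make a smooth equilibrium with positive second variation a strong local minimiser.

Grabovsky and Mengesha proved this, first for variations bounded in $W^{1,\infty}$ \cite{GM07}, and then for all uniformly small variations when the integrand has power growth \cite{GM09}. Campos Cordero \cite{CC} gave another proof, starting from a result of Zhang \cite{Z92}. Campos Cordero and Koumatos \cite{CCK} extended the theorem to domains with edges and corners. An example of Kristensen and Taheri \cite{KT} shows that Lipschitz regularity of the equilibrium is not enough.

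All these theorems concern integrands that are finite on every matrix. None of them applies to a stored energy with the basic properties
\begin{equation}\label{eq:blow}
W(x,F)\to\infty\ \text{ as }\det F\to0^+,\qquad W(x,F)=\infty\ \text{ if }\det F\le0 .
\end{equation}
For such energies there are minimality results under smallness assumptions, for instance \cite{Z91,SS}, but to our knowledge there is no theorem of Weierstrass type. To use quasiconvexity one must localise a variation, and multiplying by a cut-off function destroys the condition $\det\nabla u>0$. This obstacle is familiar from the theory of lower semicontinuity \cite{B02,CD,AFGKK}. Bene\v sov\'a and Kru\v z\'ik \cite{BK} overcame it for bi-Lipschitz maps of the plane.

The aim of this paper is to prove the sufficiency theorem for nonlinear elasticity. There are two results, both valid in every dimension and for mixed boundary conditions on the domains of \cite{CCK}.
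\begin{itemize}
\item Theorem \ref{thm:B} makes \emph{no growth assumption}. It gives minimality among all nearby deformations whose gradients lie in an arbitrary fixed compact set of matrices with positive determinant.
\item Theorem \ref{thm:S} gives minimality among \emph{all} deformations in an $L^1$ neighbourhood. It assumes that $W$ is comparable to a function such as
\begin{equation}\label{eq:model}
|F|^p+|F^{-1}|^p\det F=|F|^p+\frac{|\cof F|^p}{(\det F)^{p-1}},\qquad p>d,
\end{equation}
which is the growth in Ball's invertibility theorem \cite{B81}. The equilibrium then lies in a potential well, and is Lyapunov stable for every motion that does not create energy.
\end{itemize}
For energies outside the second class, such as the neo-Hookean energy, we obtain only the first conclusion. Self-contact of the free boundary is not modelled.

As in \cite{GM09,CCK}, we split a variation into a weak part, governed by the second variation, and a strong part, governed by quasiconvexity. Here the splitting is a composition of maps. The strong part is localised by an orientation-preserving cut-off that works at a variable scale and up to a free boundary.

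The cut-off draws on geometric topology. Pulling a homeomorphism back by an immersion, and closing up a collar by making it periodic, are ideas from the deformation theory of Edwards and Kirby \cite{EK}. Sullivan \cite{Su} adapted that theory to bi-Lipschitz maps (see also \cite{TV}), and the interior bi-Lipschitz case of our cut-off is essentially his theorem. We use a Whitney decomposition in place of his hyperbolic manifolds. The construction composes a map with its inverse, and for Sobolev maps such compositions can have infinite energy. We separate the factors by random translations, a device of Conti and Dolzmann \cite{CD}, and remove the resulting error by an absorption argument.

The paper is organised as follows. Section \ref{sec:prelim} fixes the hypotheses and the quasiconvexity conditions, and Section \ref{sec:nec} shows that these conditions are necessary. In Section \ref{sec:suff} we state the sufficiency theorems and deduce them from the cut-off theorem, which is proved in Section \ref{sec:cut}. The proofs of two technical lemmas are in Section \ref{sec:app}.

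\section{Preliminaries \& Definitions}\label{sec:prelim}

Throughout, $p>d\ge2$, $|F|$ is the operator norm, $\I$ is the identity matrix and $\Mp=\{F\in\R^{d\times d}:\det F>0\}$. Maps in $W^{1,p}$ take values in $\R^d$ and are taken to be continuous. They satisfy the area formula. Hence, if $\det\nabla h>0$ a.e., preimages of null sets under $h$ are null, and the chain rule holds when $h$ is composed on either side with a bi-Lipschitz map.

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. The clamped boundary $\Gamma_D\subset\partial\Omega$ is non-empty, equals the relative interior of its closure, and satisfies
\begin{equation}\label{eq:thick}
\mathcal H^{d-1}(\Gamma_D\cap B(x,r))\ge c\,r^{d-1}\qquad(x\in\Gamma_D,\ 0<r<1).
\end{equation}
The free boundary $\Gamma_N=\partial\Omega\setminus\overline{\Gamma_D}$ may be empty, and $\partial\Omega=\Gamma_D\cup\overline{\Gamma_N}$.

Following \cite{CCK}, we assume that $\Omega$ is diffeomorphic to a cone near each $x_0\in\overline{\Gamma_N}$. That is, there are an open cone $\Cc(x_0)$ with vertex $0$ and a $C^1$ diffeomorphism $g$, defined on a neighbourhood $U$ of $x_0$, with
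\begin{equation}\label{eq:chart}
g(x_0)=0,\qquad\nabla g(x_0)=\I,\qquad g(U\cap\Omega)=g(U)\cap\Cc(x_0).
\end{equation}

Let $u_0$ be an orientation-preserving $C^1$ diffeomorphism defined near $\overline\Omega$. We consider
\[
\En(u)=\int_\Omega W(x,\nabla u)\,dx-\Lambda(u)\quad\text{on}\quad
\mathcal A=\{u\in W^{1,p}(\Omega):u=u_0\text{ on }\Gamma_D,\ \det\nabla u>0\text{ a.e.}\},
\]
where $\Lambda(u)=\int_\Omega f_0\cdot u+\int_{\Gamma_N}t_0\cdot u$ is the work of integrable dead loads. We always assume:
\begin{itemize}
\item[\textbf{[H0]}] $W\colon\overline\Omega\times\Mp\to\R$ is continuous, and $W_F$, $W_{FF}$ exist and are continuous near $\{(x,\nabla u_0(x)):x\in\overline\Omega\}$.
\end{itemize}

\begin{definition}
A \emph{gauge} is a continuous function $w\colon\Mp\to[1,\infty)$, extended by $+\infty$ off $\Mp$, such that for $F,H\in\Mp$
\begin{equation}\label{eq:gauge}
w(F)\ge|F|^p,\qquad w(FH)\le w(F)w(H),\qquad w(F^{-1})\det F\le Cw(F),
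\end{equation}
and which is polyconvex: $w(F)$ is a convex function of the minors of $F$, defined on the half-space where the determinant is positive.
\end{definition}

The function \eqref{eq:model} is a gauge. Every gauge satisfies
\begin{equation}\label{eq:poly}
c\,(\det F)^{1-p/d}\le w(F)\le C\,(|F|+|F^{-1}|)^s
\end{equation}
for some $s>0$. The lower bound follows from \eqref{eq:gauge}. For the upper bound, use the polar decomposition to write $F$ as a product of $O(\log(|F|+|F^{-1}|))$ matrices from a fixed compact subset of $\Mp$.

We treat two settings in parallel. In the \emph{bounded setting} only [H0] is assumed, and $w$ denotes the function \eqref{eq:model}. In the \emph{Sobolev setting} we also assume, for some gauge $w$:
\begin{itemize}
\item[\textbf{[H1]}] $c\,w(F)-C\le W(x,F)\le Cw(F)$;
\item[\textbf{[H2]}] for each $\eps>0$ there is $\delta>0$ such that $|W(y,PFR)-W(x,F)|\le\eps w(F)$ whenever $|x-y|+|P-\I|+|R-\I|<\delta$.
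\end{itemize}
Condition [H1] implies the first part of \eqref{eq:blow}. For a homogeneous $C^1$ energy, [H2] follows from the usual bounds $|W_FF^T|+|F^TW_F|\le Cw$ on the stresses \cite{B02}.

Put $S(Z)=\min\{|Z|^2,1\}$ and define the excess function
\[
G(x,F)=W(x,F)-W(x,\nabla u_0(x))-W_F(x,\nabla u_0(x))\cdot(F-\nabla u_0(x)).
\]

\begin{definition}
A \emph{test map} at $x_0$ on an open cone $\Cc$, possibly $\R^d$, is a map $\varphi\in W^{1,p}(\Cc)$ that vanishes outside a bounded set and has the following property. In the bounded setting, $\nabla u_0(x_0)+\nabla\varphi$ lies a.e.\ in a compact subset of $\Mp$. In the Sobolev setting, $w(\nabla u_0(x_0)+\nabla\varphi)$ is integrable on bounded sets. No condition is imposed on $\partial\Cc$.
\end{definition}

For a constant $c_0>0$ we consider the following conditions.
\begin{itemize}
\item[(I)] $\int_\Omega W_F(x,\nabla u_0)\cdot\nabla\varphi=\Lambda(\varphi)$ for all Lipschitz $\varphi$ vanishing on $\Gamma_D$.
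\item[(II)] $\int_\Omega W_{FF}(x,\nabla u_0)\nabla\varphi\cdot\nabla\varphi\ge c_0\int_\Omega|\nabla\varphi|^2$ for the same $\varphi$.
\item[(III)] For all $x_0\in\overline\Omega$ and all test maps on $\Cc=\R^d$,
\begin{equation}\label{eq:qc}
\int_\Cc G(x_0,\nabla u_0(x_0)+\nabla\varphi)\,dy\ge c_0\int_\Cc S(\nabla\varphi)\,dy .
\end{equation}
\item[(IV)] For all $x_0\in\overline{\Gamma_N}$, inequality \eqref{eq:qc} holds for all test maps on $\Cc=\Cc(x_0)$.
\end{itemize}
In the Sobolev setting, (III) is a strict form of $W^{1,p}$-quasiconvexity \cite{BMu} at the single matrix $\nabla u_0(x_0)$.

A map in $W^{1,p}(\Omega)$ that vanishes on $\Gamma_D$ is a $W^{1,p}$ limit of Lipschitz maps vanishing there: truncate its components near zero, extend and mollify. So (I) gives
\begin{equation}\label{eq:excess}
\En(u)-\En(u_0)=\int_\Omega G(x,\nabla u)\,dx .
\end{equation}

\begin{definition}
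In the Sobolev setting, $u_0$ is a \emph{non-degenerate strong local minimiser} if there are $c,\delta>0$ such that
\begin{equation}\label{eq:min}
\En(u)-\En(u_0)\ge c\int_\Omega S(\nabla u-\nabla u_0)\,dx
\end{equation}
for all $u\in\mathcal A$ with $\|u-u_0\|_{L^\infty}<\delta$. In the bounded setting we require a $c>0$ such that, for every compact $\KK\subset\Mp$, there is $\delta>0$ for which \eqref{eq:min} holds whenever also $\nabla u\in\KK$ a.e.
\end{definition}

We may take $u_0(\Omega)$ as the reference configuration. This replaces $W(x,F)$ by $W(x,F\nabla u_0)/\det\nabla u_0$ and $\Cc(x_0)$ by $\nabla u_0(x_0)\Cc(x_0)$, and it preserves all hypotheses and conclusions up to the values of the constants. \emph{In all proofs we therefore assume $u_0=\id$.} We then write
\[
q(F)=S(F-\I),\qquad e(F)=q(F)w(F).
\]

\begin{lemma}\label{lem:G}
In the Sobolev setting the following hold for $F\in\Mp$.
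\begin{itemize}
\item[(a)] $c(|F-\I|^2+|F-\I|^p)\le e\le w\le C(1+e)$, and $ce-Cq\le G\le Ce$.
\item[(b)] If $|x-y|+|P-\I|+|R-\I|\le t\le\frac12$, then
\[
|G(y,PFR)-G(x,F)|+|q(PFR)-q(F)|\le\omega(t)w(F),
\]
where $\omega(t)\to0$ as $t\to0$.
\item[(c)] For $\eps\in(0,1)$ there is $t_\eps>0$ such that, if $|P-\I|\le t\le t_\eps$, then
\[
|G(x,PF)-G(x,F)|+|q(PF)-q(F)|\le\eps\,e(PF)+Ct^2/\eps ,
\]
with $C$ independent of $\eps$.
\end{itemize}
In the bounded setting they hold on each compact subset of $\Mp$, with constants depending on the set.
\end{lemma}

\begin{proof}
On a fixed small ball around $\I$ we have $|G|\le C|F-\I|^2$ and $|G_F|\le C|F-\I|$. Outside it, $q$ is bounded below and $e$ is comparable to $w$. With [H1] this gives (a), and (b) follows from [H2]. In (c), if $PF$ is close to $\I$, the left side is at most $Ct(|PF-\I|+t)$ and we use Young's inequality. Otherwise we use (b) and $w(F)\le Ce(PF)$. On a compact set, [H1] and [H2] hold by continuity.
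\end{proof}

\section{Necessary conditions}\label{sec:nec}

\begin{theorem}\label{thm:nec}
In either setting, let $u_0$ be a non-degenerate strong local minimiser. Then, for some $c_0>0$, conditions \textup{(I)--(III)} hold and \textup{(IV)} holds at every $x_0\in\Gamma_N$. If $\partial\Omega$ is of class $C^1$ near $\overline{\Gamma_N}\setminus\Gamma_N$, then \textup{(IV)} holds on all of $\overline{\Gamma_N}$.
\end{theorem}

\begin{proof}
Inserting $\id+t\varphi$ in \eqref{eq:min} and letting $t\to0$ gives (I) and (II). Let $x_0\in\Gamma_N$, with $g$ and $\Cc$ as in \eqref{eq:chart}, or let $x_0\in\Omega$, with $g(x)=x-x_0$ and $\Cc=\R^d$. Given a test map $\varphi$, put $v_r(y)=y+r\varphi(y/r)$. Define $u_r=g^{-1}\circ v_r\circ g$ near $x_0$ and $u_r=\id$ elsewhere.

For small $r$ we have $u_r\in\mathcal A$, and $u_r\to\id$ uniformly. In the bounded setting the gradients stay in one compact set. By \eqref{eq:excess}, \eqref{eq:min} and Lemma \ref{lem:G}(b),
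\[
0\le r^{-d}\int_\Omega\bigl(G(x,\nabla u_r)-c\,q(\nabla u_r)\bigr)\,dx\longrightarrow\int_\Cc\bigl(G(x_0,\I+\nabla\varphi)-cS(\nabla\varphi)\bigr)\,dy .
\]
By Lemma \ref{lem:G}(b), condition (III) extends to $x_0\in\partial\Omega$. Finally, suppose that $\Gamma_N\ni x_i\to x_0$ and that $\partial\Omega$ is $C^1$ near $x_0$. Then $\Cc(x_i)=R_i\Cc(x_0)$ with rotations $R_i\to\I$. We test at $x_i$ with $R_i\varphi(R_i^{-1}\,\cdot)$ and pass to the limit in the same way.
\end{proof}

\section{Sufficient conditions}\label{sec:suff}

We now state the main results.

\begin{theorem}[Arbitrary stored energies]\label{thm:B}
Assume \textup{[H0]}, and let \textup{(I)--(IV)} hold in the bounded setting. Then there is $c>0$ with the following property. For every compact $\KK\subset\Mp$ there is $\delta>0$ such that
\[
\En(u)-\En(u_0)\ge c\int_\Omega\min\{|\nabla u-\nabla u_0|^2,1\}\,dx
\]
for all $u\in\mathcal A$ with $\nabla u\in\KK$ a.e.\ and $\|u-u_0\|_{L^1}<\delta$.
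\end{theorem}

\begin{theorem}[Sufficiency Theorem]\label{thm:S}
Assume \textup{[H0]--[H2]}, and let \textup{(I)--(IV)} hold in the Sobolev setting. Then there are $c,\delta>0$ such that
\[
\En(u)-\En(u_0)\ge c\int_\Omega\bigl(|\nabla u-\nabla u_0|^2+|\nabla u-\nabla u_0|^p\bigr)\,dx
\]
for all $u\in\mathcal A$ with $\|u-u_0\|_{L^1}<\delta$.
\end{theorem}

Together with Theorem \ref{thm:nec}, these results show that (I)--(IV) \emph{characterise} non-degenerate strong local minimisers, provided $\Gamma_D$ and $\Gamma_N$ meet only where $\partial\Omega$ is $C^1$. If they meet at an edge or corner, (IV) at that point is sufficient but we do not claim it is necessary.

\begin{remark}
Theorem \ref{thm:B} applies to every compressible Ogden or neo-Hookean material. Suppose that the volumetric term of such a material and its derivative have power growth. Then [H0]--[H2] hold once we add an arbitrarily small multiple of \eqref{eq:model}, written with Frobenius norms and with $p$ large.
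\end{remark}

\begin{corollary}[Energy criterion]
Under the hypotheses of Theorem \ref{thm:S}, let $t\mapsto u(t)\in\mathcal A$ be continuous in $L^1$. Let $\mathcal T(t)\ge0$ be its kinetic energy, and suppose that $\En(u(t))+\mathcal T(t)\le\En(u_0)+\beta$ for all $t\ge0$. If $\|u(0)-u_0\|_{L^1}<\delta$ and $\beta$ is small enough, then
\[
c\|\nabla u(t)-\nabla u_0\|_{L^p}^p+\mathcal T(t)\le\beta\qquad\text{for all }t\ge0 .
\]
\end{corollary}

\begin{proof}
The inequality holds as long as $\|u(t)-u_0\|_{L^1}<\delta$. By Poincar\'e's inequality it then gives $\|u(t)-u_0\|_{L^1}\le C\beta^{1/p}<\delta/2$. By continuity, the motion never leaves the neighbourhood.
\end{proof}

The proofs rest on the following theorem, which is proved in Section \ref{sec:cut}. For a closed set $K$ and a function $\ell\ge0$ on $\R^d$, define the layer
\begin{equation}\label{eq:layer}
N=\{x\in\R^d:\dist(x,\partial K)<\ell(x)\}.
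\end{equation}

\begin{theorem}[Cut-off]\label{thm:cut}
Let $D$ be $\R^d$ or a bounded Lipschitz domain, and let $w$ be a gauge. There is $r_0>0$, and for each $E\ge1$ there are $\eta,C>0$, with the following property. Let $K$ be compact with $\diam K\le r_0$, let $\ell\colon\R^d\to[0,r_0]$ be $1$-Lipschitz, and let $U$ be an open set containing $\{\dist(\cdot,K)\le2\sup\ell\}$. Suppose that $h\in W^{1,p}(D\cap U)$ satisfies
\begin{equation}\label{eq:cuthyp}
|h-\id|\le\eta\ell,\qquad\int_{D\cap B(x,\ell(x)/2)}w(\nabla h)\le E\,\ell(x)^d\quad\text{for all }x\in N .
\end{equation}
Then there is $v\in\id+W^{1,p}(D)$ with
\[
v=h\text{ on }D\cap K,\qquad v=\id\text{ on }D\setminus(K\cup N),\qquad|v-\id|\le\ell,
\]
\[
\int_{(D\cap N)\setminus K}w(\nabla v)\le C|N| .
\]
If $\nabla h$ lies a.e.\ in a compact set $\KK\subset\Mp$, the same holds with $\nabla v$ in a compact set $\KK'\subset\Mp$. In that case $\KK'$ and $C$ depend only on $\KK$, $D$ and $w$.
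\end{theorem}

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:S}}

We show that, for $\delta$ small,
\begin{equation}\label{eq:goal}
\int_\Omega G(x,\nabla u)\ge\frac{c_0}8\int_\Omega q(\nabla u)
\end{equation}
for all competitors $u$ of finite energy. By \eqref{eq:excess} this is Theorem \ref{thm:B}, and with Lemma \ref{lem:G}(a) it gives Theorem \ref{thm:S}. In the bounded setting, every map constructed below has its gradient in one compact subset of $\Mp$, determined by $\KK$ and $\Omega$. So Lemma \ref{lem:G} applies, and the maps used in (III) and (IV) are test maps of the required kind. The two proofs are then identical.

Suppose that \eqref{eq:goal} fails for a sequence $u_k\to\id$ in $L^1$, and put $\alpha_k^2=\int_\Omega e(\nabla u_k)$. Lemma \ref{lem:G}(a) gives
\begin{equation}\label{eq:alpha}
0<\alpha_k^2\le C\int_\Omega q(\nabla u_k)\le C|\Omega| .
\end{equation}
Hence $(u_k)$ is bounded in $W^{1,p}$ and converges uniformly. We pass to subsequences without relabelling.

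\medskip\noindent\textbf{Step 1.} \emph{We claim that $\alpha_k\to0$.} We use the blow-up method of \cite{FM}. Let $\mu,\gamma,\nu$ be the weak$^*$ limits on $\overline\Omega$ of $w(\nabla u_k)\,dx$, $G(x,\nabla u_k)\,dx$ and $q(\nabla u_k)\,dx$. The measure $\nu$ is absolutely continuous. The singular part of $\gamma$ is non-negative, because $G\ge-C$.

For a.e.\ $x_0\in\Omega$ these measures have finite densities $\mu_0,\gamma_0,\nu_0$, and $|\mu-\mu_0\mathcal L^d|(B(x_0,r))=o(r^d)$. Fix such a point and $\theta\in(0,\frac14)$. For small $r$,
\[
\mu(\overline{B(x,\theta r)})\le(\mu_0|B(0,1)|+1)(\theta r)^d\qquad\text{for all }x\in B(x_0,2r).
\]
Take such an $r$ with $\mu(\partial B(x_0,r))=0$, and let $K=\overline{B(x_0,r)}$ and $\ell\equiv\theta r$. Every ball $B(x,\ell/2)$, $x\in N$, lies in one of finitely many of the balls above. So for large $k$ the map $u_k$ satisfies \eqref{eq:cuthyp} with $E=\mu_0|B(0,1)|+2$.

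Apply (III) to the map given by Theorem \ref{thm:cut} with $D=\R^d$. Since $|N|\le C\theta r^d$, we get
\[
c_0\int_Kq(\nabla u_k)\le\int_KG(x,\nabla u_k)+\omega(r)\int_Kw(\nabla u_k)+C\theta r^d,
\]
where $C$ does not depend on $k$, $r$ or $\theta$. Let $k\to\infty$, divide by $|K|$, and let $r\to0$ and then $\theta\to0$. This gives $c_0\nu_0\le\gamma_0$. Therefore
\[
c_0\nu(\overline\Omega)\le\gamma(\overline\Omega)\le\tfrac{c_0}8\nu(\overline\Omega).
\]
So $\nu=0$, and the claim follows from \eqref{eq:alpha}.

\medskip\noindent\textbf{Step 2.} \emph{We factor $u_k$ as $T_k\circ h_k$.} This is a multiplicative form of the decomposition by Lipschitz truncation in \cite{FMP,GM09}. We drop the index $k$.

Extend $u-\id$ by Stein's operator to a map $\varphi$ on $\R^d$ supported in a fixed ball, and put
\[
f=\mathbf 1_\Omega\,e(\nabla u)+|\nabla\varphi|^2+|\nabla\varphi|^p .
\]
By Lemma \ref{lem:G}(a) and Poincar\'e's inequality, $\int f\le C\alpha^2$.

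We use a small constant $\kappa_0$, fixed at the end of this step, and an arbitrary $\eps\in(0,1)$. Let $\kappa_+\le\eps\kappa_0$ be as small as Step 3 requires. In Steps 2 and 3, $C$ is independent of $k$, $\eps$, $\kappa_0$ and $\kappa_+$. With $\mathcal M$ the uncentred maximal operator,
\[
\sum_{j\ge0}(2^{-j}\kappa_+)^2\,\bigl|\{\mathcal M\sqrt f>2^{-j}\kappa_+\}\bigr|\le C\|\mathcal M\sqrt f\|_{L^2}^2\le C\alpha^2 .
\]
Some term with $j\le\eps^{-2}$ is at most $C\eps^2\alpha^2$. Along a subsequence the corresponding level $\kappa=2^{-j}\kappa_+$ does not depend on $k$. Define the open set
\[
O=\{\mathcal M\sqrt f>\kappa\}\cup\{\mathcal Mf>\kappa_0^2\},
\]
and let $Z=\R^d\setminus O$ and $\ell=\dist(\cdot,Z)$. By the weak $(1,1)$ inequality,
\begin{equation}\label{eq:O}
\kappa^2|O|\le C\eps^2\alpha^2 .
\end{equation}
In particular $\sup\ell\to0$ as $k\to\infty$.

The map $\varphi$ is $C\kappa$-Lipschitz on $Z$, by the usual chaining argument. It is also $C\kappa$-Lipschitz on $Z\cup\Gamma_D$. Indeed, let $z\in Z\cap\operatorname{supp}\varphi$ and $y\in\Gamma_D$, put $r=|z-y|$, and let $\bar\varphi$ be the mean of $\varphi$ on $B(z,3r)$. Chaining gives $|\varphi(z)-\bar\varphi|\le C\kappa r$. By \eqref{eq:thick} and the trace and Poincar\'e inequalities,
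\[
c\,r^{d-1}|\bar\varphi|\le\int_{\Gamma_D\cap B(y,r)}|\varphi-\bar\varphi|\,d\mathcal H^{d-1}\le C\int_{B(z,3r)}|\nabla\varphi|\le C\kappa r^d .
\]

Let $\psi$ be a $C\kappa$-Lipschitz extension to $\R^d$ of $\varphi|_{Z\cup\Gamma_D}$. For small $\kappa_0$, the map $T=\id+\psi$ is a bi-Lipschitz homeomorphism of $\R^d$ with $|\nabla T-\I|\le C\kappa\le\frac12$. Set
\[
h=T^{-1}\circ u\quad\text{on }\overline\Omega .
\]
Then $h=\id$ on $(Z\cap\overline\Omega)\cup\Gamma_D$, and $w(\nabla h)\le Cw(\nabla u)\le C(1+f)$.

Let $x\in O$, and let $z\in Z$ be a nearest point. The mean of $f$ on $B(z,2\ell(x))$ is at most $\kappa_0^2$. By Morrey's inequality and $\varphi(z)=\psi(z)$, we get $|\varphi(x)-\psi(x)|\le C\kappa_0^{2/p}\ell(x)$. Hence
\begin{equation}\label{eq:hgood}
|h-\id|\le C\kappa_0^{2/p}\ell,\qquad\int_{\Omega\cap B(x,\ell(x)/2)}w(\nabla h)\le C_1\ell(x)^d\quad(x\in\R^d),
\end{equation}
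with $C_1$ independent of $\kappa_0$. Put $E=C_1+w(\I)|B(0,1)|$. We fix $\kappa_0$ so that $C\kappa_0^{2/p}$ is at most the number $\eta$ of Theorem \ref{thm:cut} for this $E$, both for $D=\Omega$ and for $D=\R^d$.

\medskip\noindent\textbf{Step 3.} \emph{The two factors act independently, and $T$ does not lower the energy.} Put $\hat G=G-\frac{c_0}4q$. Almost everywhere on $Z\cap\Omega$ we have $\nabla u=\nabla T$ and $\nabla h=\I$. On $O\cap\Omega$ we have $\nabla u=P\nabla h$, where $P=\nabla T(h)$ and $|P-\I|\le C\kappa$. So, for $\kappa_+$ small, Lemma \ref{lem:G}(c) gives
\[
\bigl|\hat G(x,\nabla u)-\hat G(x,\nabla T)-\hat G(x,\nabla h)\bigr|\le C\bigl(\eps\,e(\nabla u)+\kappa^2/\eps\bigr)\mathbf 1_O .
\]
By \eqref{eq:O}, the integral of the right side over $\Omega$ is at most $C\eps\alpha^2$.

For $\kappa_+$ small, Taylor's theorem gives
\[
G(x,\nabla T)\ge\tfrac12W_{FF}(x,\I)\nabla\psi\cdot\nabla\psi-\tfrac{c_0}4|\nabla\psi|^2 .
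\]
Since $\psi=0$ on $\Gamma_D$, condition (II) yields $\int_\Omega\hat G(x,\nabla T)\ge0$. Therefore
\begin{equation}\label{eq:split}
\int_\Omega\hat G(x,\nabla u)\ge\int_\Omega\hat G(x,\nabla h)-C\eps\alpha^2 .
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{We claim that, with $C$ independent of $\eps$,}
\begin{equation}\label{eq:strong}
\int_\Omega\hat G(x,\nabla h_k)\ge-C\eps\alpha_k^2-o(\alpha_k^2)\qquad(k\to\infty).
\end{equation}

To each $x_0\in\overline\Omega$ we attach a chart $g$ and a ball $B(x_0,r)$. If $x_0\in\overline{\Gamma_N}$, the chart is given by \eqref{eq:chart}. Otherwise $g(x)=x-x_0$, and the ball is disjoint from $\overline{\Gamma_N}$. By Lemma \ref{lem:G}(b) we can take $r$ so small that
\begin{equation}\label{eq:freeze}
\bigl|\hat G\bigl(x_0,\nabla g(y)F\nabla g(x)^{-1}\bigr)\det\nabla g(x)-\hat G(x,F)\bigr|\le\eps\kappa^2w(F)
\end{equation}
for $x\in\overline\Omega\cap B(x_0,r)$ and $y\in B(x_0,r)$. Finitely many of the balls $B(x_j,r_j/2)$ cover $\overline\Omega$.

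By \eqref{eq:O}, we may assume that $\alpha_k^{-2}\mathbf 1_{O_k}\,dx$ converges weakly$^*$ to a finite measure $\sigma$. Choose a grid of closed cubes $K$, of diameter less than $r_0$ and less than every $r_j/4$, with $\sigma(\partial K)=0$. Fix a cube $K$ meeting $\Omega$. It lies in some $B(x_j,3r_j/4)$. The layer $N_k$ defined by $K$ and $\ell_k$ is contained in $O_k$ and shrinks to $\partial K$. Hence
\begin{equation}\label{eq:N}
|N_k|=o(\alpha_k^2).
\end{equation}

Let $k$ be large. If $x_j\in\overline{\Gamma_N}$, apply Theorem \ref{thm:cut} to $h_k$ with $D=\Omega$. Otherwise $\partial\Omega\cap B(x_j,r_j)\subset\Gamma_D$, so we may extend $h_k$ to this ball by the identity and apply the theorem with $D=\R^d$. In both cases \eqref{eq:hgood} gives \eqref{eq:cuthyp}.

The resulting map $v_k$ is the identity outside $K\cup N_k$, and also outside $O_k$, because $|v_k-\id|\le\ell_k$. Thus $g\circ v_k\circ g^{-1}-\id$, extended by zero, is a test map on $\Cc(x_j)$ in the first case and on $\R^d$ in the second. Its gradient vanishes a.e.\ off $g(O_k)$. Using (IV) or (III), a change of variables and \eqref{eq:freeze}, we obtain
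\[
0\le\int_{\Omega\cap K}\hat G(x,\nabla h_k)+\eps\kappa^2\int_{\Omega\cap K\cap O_k}w(\nabla h_k)+C|N_k| .
\]
Now sum over the finitely many cubes. By \eqref{eq:O},
\[
\kappa^2\int_{\Omega\cap O_k}w(\nabla h_k)\le C\kappa^2(|O_k|+\alpha_k^2)\le C\alpha_k^2 .
\]
Together with \eqref{eq:N}, this proves \eqref{eq:strong}.

\medskip\noindent\textbf{Step 5.} By \eqref{eq:split} and \eqref{eq:strong}, $\int_\Omega\hat G(x,\nabla u_k)\ge-C\eps\alpha_k^2-o(\alpha_k^2)$. But \eqref{eq:goal} fails for $u_k$, so by \eqref{eq:alpha}
\[
\int_\Omega\hat G(x,\nabla u_k)<-\frac{c_0}8\int_\Omega q(\nabla u_k)\le-c\,\alpha_k^2 .
\]
Neither $c$ nor $C$ depends on $\eps$. For small $\eps$ this is a contradiction. \qed

\section{The cut-off theorem}\label{sec:cut}

We first reduce the theorem to the problem of filling a ball, and then solve that problem. The solution uses the reduction again. To break this circle we work with the truncated gauges
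\[
w_n(F)=|F|^p+\min\{w(F),n\},\qquad n\ge1 .
\]
They are finite and continuous on all of $\R^{d\times d}$, by \eqref{eq:poly}. They satisfy $w_n\le2w$ and $w_n(FH)\le w_n(F)w_n(H)$. Below, $\Psi$ stands for $w$ or for one of the $w_n$, and no constant depends on $n$ unless we say so.

We need two lemmas, whose proofs are in Section \ref{sec:app}.

\begin{lemma}\label{lem:inv}
Let $U$ be bounded and open, and let $h\in W^{1,p}(U)$ satisfy $|h-\id|\le\eta$ and $\int_Uw(\nabla h)<\infty$. Put $U'=\{x\in U:\dist(x,\partial U)>2\eta\}$. Then $h$ is a homeomorphism of $h^{-1}(U')$ onto $U'$. Its inverse belongs to $W^{1,p}(U')$, has gradient $(\nabla h)^{-1}\circ h^{-1}$, and satisfies $\int_{U'}w(\nabla h^{-1})\le C\int_Uw(\nabla h)$.
\end{lemma}

\begin{lemma}\label{lem:avg}
Let $f\in W^{1,p}(U')$ and $g\in W^{1,p}(U)$, where $U$ and $U'$ are bounded and open and $g(U)+B(0,\tau)\Subset U'$. Then $f(g+b)\in W^{1,p}(U)$ for a.e.\ $b\in B(0,\tau)$, and
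\[
\int_{B(0,\tau)}\int_U\Psi\bigl(\nabla[f(g+b)]\bigr)\,dx\,db\le\int_{U'}\Psi(\nabla f)\int_U\Psi(\nabla g).
\]
\end{lemma}

Write $A(s,t)=\{2^s<|x|<2^t\}$, $A=A(-12,32)$ and $B=B(0,2^{32})$. A \emph{filling} of $f\in W^{1,p}(A)$ is a map $v\in W^{1,p}(B)$ with $v=f$ on $A(30,32)$ and $|v|\le2^{33}$. A filling is not required to preserve orientation.

\subsection{Reduction to the filling problem}

\begin{lemma}\label{lem:red}
There is $C_*=C_*(d,w)\ge1$ with the following property. Let $D$ be bounded and open, let $K$ be closed, and let $\ell\ge0$ be bounded and $1$-Lipschitz. Put $\rho=\dist(\cdot,K)$, and define $N$ by \eqref{eq:layer}. For $x\in D$ with $0<\rho(x)<\ell(x)/4$, put $B_x=B(x,\ell(x)/8)$. Let $\eta\le1/C_*$ and $E\ge1$, and assume the following.
\begin{itemize}
\item[(i)] The map $h$ is of class $W^{1,p}$ on $D$ and on each $B_x$. It satisfies $|h-\id|\le\eta\ell$ on these sets, and $\int_{B_x}w(\nabla h)\le E|B_x|$.
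\item[(ii)] Every $f\in W^{1,p}(A)$ with $|f-\id|\le C_*\eta$ and $\int_Aw(\nabla f)\le C_*E$ has a filling $v_f$ with $\int_B\Psi(\nabla v_f)\le X$.
\end{itemize}
Then there is $v\in W^{1,p}(D)$ with $v=h$ on $D\cap K$, $v=\id$ on $D\setminus(K\cup N)$, $|v-\id|\le\ell$ and
\[
\int_{(D\cap N)\setminus K}\Psi(\nabla v)\le C_*(E+X)|N| .
\]
\end{lemma}

We use the relative $h$-principle for immersions near a polyhedron of positive codimension \cite{Hirsch}, \cite[\S7.2]{EM}, in the following form.

\begin{quote}
Let $\sigma\subset\R^d$ be a closed cube of dimension between $1$ and $d-1$. Let $\pi$ be a smooth map into $\R^d$, defined near $\partial\sigma$, with $\det\nabla\pi>0$. Let $\Phi\colon\sigma\to\Mp$ be continuous and equal to $\nabla\pi$ on $\partial\sigma$. Then the germ of $\pi$ along $\partial\sigma$ extends to a smooth map near $\sigma$ with positive Jacobian, whose gradient on $\sigma$ is homotopic to $\Phi$ in $\Mp$ relative to $\partial\sigma$.
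\end{quote}

\begin{proof}[Proof of Lemma \ref{lem:red}]
\textbf{Step 1.} \emph{A Whitney complex.} Let $c\in(0,\frac1{100})$ be fixed below, and put
\[
V=\{\rho<\ell/4\},\qquad\lambda=c\ell,\qquad t=\min\{\lambda,\tfrac1{10}\dist(\cdot,\R^d\setminus V)\}.
\]
The function $t$ is $\frac1{10}$-Lipschitz, is positive exactly on $V$, and equals $\lambda$ where $\rho\le\ell/16$. The maximal closed dyadic cubes $Q$ with $\diam Q\le\min_Qt$ tile $V$, and $\diam Q\le t\le3\diam Q$ on $Q$. In particular, cubes that touch have comparable sizes. Subdivide the faces wherever a smaller cube meets a larger one. This gives a cell complex whose closed cells are dyadic cubes of dimensions $0,\dots,d$.

For a vertex $z$, let $t_z$ and $\lambda_z$ be the largest powers of $2$ not exceeding $t(z)$ and $\lambda(z)$. Fix a power of two $\epsilon_d\le1/(3\sqrt d)$, and let $b_z$ be a point of $\epsilon_d\lambda_z\mathbb Z^d$ nearest to $z$. Define
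\[
\pi_z(x)=b_z+(\lambda_z/t_z)(x-z).
\]
If $t(z)=\lambda(z)$, then $z$ belongs to this lattice and $\pi_z=\id$.

Given a closed cell, let $z_0$ be its lexicographically first vertex. Use the \emph{normalised coordinates} $(x-z_0)/t_{z_0}$ in the source and $(y-b_{z_0})/\lambda_{z_0}$ in the target. The \emph{type} of the cell consists of its cell structure and the data $(t_z,\lambda_z,b_z)$ of its vertices, expressed in these coordinates. The ratios $t_z/t_{z_0}$ and $\lambda_z/\lambda_{z_0}$ belong to $\{\frac12,1,2\}$. The points $(b_z-b_{z_0})/\lambda_{z_0}$ lie in a bounded part of $\frac12\epsilon_d\mathbb Z^d$. So all types belong to a finite list that depends only on $d$, and not on $c$.

\medskip\noindent\textbf{Step 2.} \emph{An immersion near the $(d-1)$-skeleton.} We construct, by induction over the skeleta, a germ $\pi$ of a smooth map with positive Jacobian. With it we construct a homotopy $H$, on the skeleton, from $\nabla\pi$ to $\I$ in $\Mp$ modulo positive scalars. At a vertex $z$ we take $\pi=\pi_z$ and the constant homotopy.

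Let $\sigma$ be a cell of dimension at most $d-1$, with $\pi$ and $H$ already defined along $\partial\sigma$. By the homotopy extension property, $H$ extends to a homotopy on $\sigma$ from some $\Phi$ to $\I$. The $h$-principle then extends $\pi$, and hence $H$, over $\sigma$. If all the $\pi_z$, $z\in\sigma$, are the same affine map, we use that map and the constant homotopy instead. We make this choice once for each type, in normalised coordinates. This is consistent, because the type of a cell determines the types and normalisations of its faces.

In normalised coordinates, the germ of $\pi$ along the boundary of a cube $Q$ is one of finitely many models. Hence there is $\delta=\delta(d)>0$ such that it has a representative $\pi_Q$ on the $\delta\diam Q$-neighbourhood of $\partial Q$ with the following properties.
\begin{itemize}
\item In normalised coordinates, $\pi_Q$ is bounded in $C^2$ and its Jacobian is bounded below, by constants depending only on $d$.
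\item $\pi_Q=\pi_{Q'}$ within distance $\delta\min\{\diam Q,\diam Q'\}$ of $Q\cap Q'$.
\item If $Q$ meets $K$, then $\pi_Q=\id$.
\end{itemize}
The last property holds because $\rho\le\ell/16$ on such a cube. For $x\in Q$, the image of $\pi_Q$ lies within distance $C(d)\lambda(x)$ of $x$. We now fix $c=c(d)$ so that this distance is less than $\ell(x)/16$.

\medskip\noindent\textbf{Step 3.} \emph{Definition of $v$.} Put $v=\id$ outside $V$, and $v=h$ on $Q\cap D$ if $Q$ meets $K$. Let $Q$ be a cube that meets $D$ but not $K$, and pick $x\in Q\cap D$. Then $\pi_Q$ takes values in $B_x$. In normalised coordinates, $h$ is $C\eta$-close to the identity on $B_x$ and has energy at most $CE$ there.

For $\eta$ small and $y$ within $\frac\delta2\diam Q$ of $\partial Q$, the inverse function theorem gives a unique point $h_Q(y)$ near $y$ with
\[
\pi_Q(h_Q(y))=h(\pi_Q(y)).
\]
We have $\nabla h_Q=\nabla\pi_Q(h_Q)^{-1}\nabla h(\pi_Q)\nabla\pi_Q$. The scale factor $\lambda_{z_0}/t_{z_0}$ cancels in this product, and $\pi_Q$ has bounded multiplicity. Hence, on this neighbourhood of $\partial Q$,
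\[
|h_Q-\id|\le C\eta\diam Q,\qquad\int w(\nabla h_Q)\le CE|Q| .
\]

Let $\Theta(y)_i=\frac12+\frac12\tanh(Ry_i)$, with $R=R(d)$ so large that $\Theta$ maps $\{|y|>2^{-13}\}$ to within $\delta/2$ of the boundary of the unit cube. Let $\Theta_Q$ be its rescaled copy, a diffeomorphism of $\R^d$ onto the interior of $Q$. For $C_*$ large, $f=\Theta_Q^{-1}\circ h_Q\circ\Theta_Q$ is defined on $A$ and satisfies the bounds in (ii). Put
\[
v=\Theta_Q\circ v_f\circ\Theta_Q^{-1}\ \text{ on }\Theta_Q(B),\qquad v=h_Q\ \text{ on }Q\setminus\Theta_Q(B).
\]
Since $|v_f|\le2^{33}$, we get $\int_Q\Psi(\nabla v)\le C(E+X)|Q|$ and $|v-\id|\le2\diam Q$.

If $Q$ meets both $K$ and $D\setminus K$, then $Q\subset B_x$ for some $x$ with $|B_x|\le C|Q|$. So $\int_Qw(\nabla h)\le CE|Q|$. All cubes of these two kinds lie in $N$, and summing over them gives the energy bound.

The definitions agree on common faces, by the properties of $\pi_Q$. So $v$ is continuous and locally of class $W^{1,p}$ on $D\cap V$. Moreover $\nabla v\in L^p$ and $|v-\id|\le Ct\le C\dist(\cdot,\R^d\setminus V)$ there. Hence $v\in W^{1,p}(D)$. Finally, on $K\setminus V$ we have $\ell=0$, so $h=\id=v$ there.
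\end{proof}

\begin{remark}\label{rem:bounded}
If $\nabla h$ lies in a compact set $\KK\subset\Mp$, the maps $f$ in Step 3 have gradients in a compact set depending only on $\KK$. Only these $f$ need to be filled. If their fillings have gradients in a fixed compact subset of $\Mp$, then so does $v$.
\end{remark}

\subsection{Filling a ball}

\begin{proposition}\label{prop:fill}
\textup{(a)} There is $\eta>0$ such that every $h\in W^{1,p}(A)$ with $|h-\id|\le\eta$ and $\nabla h$ in a compact set $\KK\subset\Mp$ has a filling whose gradient lies in a compact subset of $\Mp$ depending only on $\KK$.

\textup{(b)} For every $E\ge1$ there are $\eta,X>0$ such that every $h\in W^{1,p}(A)$ with $|h-\id|\le\eta$ and $\int_Aw(\nabla h)\le E$ has a filling $v$ with $\int_Bw(\nabla v)\le X$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The basic formula, and proof of \textup{(a)}.} Let $\Delta(x)=2^{20}x$. Fix a smooth radial diffeomorphism $\Sigma$ of $\R^d$ with $\Sigma=\id$ for $|x|\le\frac12$ and $\Sigma=\Delta$ for $|x|\ge2$. On $A(-12,12)$ define
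\[
h_1=\Delta^{-1}\circ h\circ\Delta,\qquad h_2=\Sigma^{-1}\circ h\circ\Sigma .
\]
For small $\eta$, we have $h_2=h_1$ on $A(2,12)$ and $h_2=h$ on $A(-12,-2)$. By Lemma \ref{lem:inv}, $h_2^{-1}$ exists on $A(-11,11)$. The maps $h_1$, $h_2$ and $h_2^{-1}$ are $C\eta$-close to the identity and have energy at most $C\int_Aw(\nabla h)$.

Suppose that $v\in W^{1,p}(A(-10,10))$ takes values in $A(-11,11)$ and that
\begin{equation}\label{eq:ends}
v=h\ \text{ near }\{|x|=2^{10}\},\qquad v=h_1\ \text{ near }\{|x|=2^{-10}\}.
\end{equation}
Extend $v$ outwards by $h$, and inwards by the rule $v=\Delta^{-1}\circ v\circ\Delta$ and $v(0)=0$. The pieces match by \eqref{eq:ends}, and the result is a filling of $h$. Its gradient takes no new values on $B(0,2^{10})$, and its energy there is at most twice its energy on $A(-10,10)$.

The map $v=h_1\circ h_2^{-1}\circ h$ satisfies \eqref{eq:ends}. This proves (a). In case (b) this composition may have infinite energy, and we must modify it.

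\medskip\noindent\textbf{Step 2.} \emph{A quantity to absorb.} With $\beta=1-d/p$ and $s$ as in \eqref{eq:poly}, put
\[
L=\frac{d+1}\beta,\qquad M=L+2s+2,\qquad m=\frac{L^2}p+3L+1,\qquad m'=m\beta-\frac Lp-1 .
\]
Then
\begin{equation}\label{eq:exp}
Lm'=md+2L+1,\qquad\text{and in particular }m'>1 .
\end{equation}
Let $\mathcal F(\eta)$ be the set of $h\in W^{1,p}(A)$ with $|h-\id|\le\eta$ and $\int_Aw(\nabla h)\le\eta^{-L}$. Let $X_n(h)$ be the infimum of $\int_Bw_n(\nabla v)$ over all fillings $v$ of $h$. For a small $\eta_0$, define
\[
Y_n=\sup\{\eta^MX_n(h):0<\eta\le\eta_0,\ h\in\mathcal F(\eta)\}.
\]
Linear interpolation between $h$ and $\id$ gives $X_n(h)\le C(n+\eta^{-L})$, so $Y_n<\infty$. We will show that $Y_n\le1$, for an $\eta_0$ independent of $n$. In Steps 3 and 4, $h\in\mathcal F(\eta)$ with $\eta\le\eta_0$, and constants are independent of $n$, $\eta$ and $\eta_0$.

\medskip\noindent\textbf{Step 3.} \emph{Approximate cancellation.} Put $\tau=\eta^m$. For $a,b\in B(0,\tau)$, define on $A(-10,10)$
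\[
g_a^+=h_1(h_2^{-1}+a),\qquad g_b^-=h_2^{-1}(h+b).
\]
By Lemma \ref{lem:avg} with $\Psi=w$, there are measurable sets $\mathcal G^\pm\subset B(0,\tau)$, each of at least half the measure of the ball, such that
\begin{equation}\label{eq:genergy}
\int w(\nabla g_a^+)+\int w(\nabla g_b^-)\le C\eta^{-md-2L}\qquad(a\in\mathcal G^+,\ b\in\mathcal G^-).
\end{equation}
On $A(3,7)$ we have $g_a^+=h_2(h_2^{-1}+a)$, and on $A(-7,-3)$ we have $g_b^-=h_2^{-1}(h_2+b)$. By Morrey's inequality, on these two annuli
\begin{equation}\label{eq:gclose}
|g_a^+-\id|\le C\eta^{m'+1}\quad\text{and}\quad|g_b^--\id|\le C\eta^{m'+1},\quad\text{respectively},
\end{equation}
because $\eta^{-L/p}\tau^\beta=\eta^{m'+1}$.

We apply Lemma \ref{lem:red} with $\Psi=w_n$ and $\ell\equiv2^{-10}$. For $g_a^+$ we take $D=A(3,7)$ and $K=\{|x|\le2^4\}$. For $g_b^-$ we take $D=A(-7,-3)$ and $K=\{|x|\ge2^{-4}\}$. By \eqref{eq:exp}--\eqref{eq:gclose}, for $\eta_0$ small every map $f$ in hypothesis (ii) belongs to $\mathcal F(\eta^{m'})$. So (ii) holds with $X=(1+Y_n)\eta^{-m'M}$, by the definition of $Y_n$. We obtain maps $\hat g_a^+$ and $\hat g_b^-$ in $W^{1,p}(A(-10,10))$, within $2^{-10}$ of the identity, such that
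\begin{align*}
\hat g_a^+&=g_a^+\ \text{ for }|x|\le2^4,&\hat g_a^+&=\id\ \text{ for }|x|\ge2^5,\\
\hat g_b^-&=g_b^-\ \text{ for }|x|\ge2^{-4},&\hat g_b^-&=\id\ \text{ for }|x|\le2^{-5},
\end{align*}
and each has $w_n$-energy at most $C(1+Y_n)\eta^{-m'M}$. We extend $\hat g_a^+$ by the identity for $|x|\ge2^{10}$.

These requirements define closed subsets of $\overline{B(0,\tau)}\times W^{1,p}$. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, we may take $a\mapsto\hat g_a^+$ and $b\mapsto\hat g_b^-$ to be Lebesgue measurable.

Fix $\zeta\in C_c^\infty(A(-9,9))$ with $\zeta=1$ on $A(-8,8)$, and put $\vartheta_a(y)=y+\zeta(y)a$. For small $\eta_0$ this is a diffeomorphism with $|\nabla\vartheta_a-\I|\le\frac12$. Define
\[
v=\hat g_a^+\circ\vartheta_b\circ h\ \text{ on }A(-1,10),\qquad v=h_1\circ\vartheta_a\circ\hat g_b^-\ \text{ on }A(-10,1).
\]
On $A(-1,1)$ both expressions equal $h_1(h_2^{-1}(h+b)+a)$, and \eqref{eq:ends} holds.

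On $A(6,10)$ we have $v=\vartheta_b\circ h$, and on $A(-10,-6)$ we have $v=h_1\circ\vartheta_a$. The energy on these annuli is at most $C\eta^{-L}$. On the remaining part,
\[
v=\hat g_a^+(h+b)\ \text{ on }A(-1,7),\qquad v=h_1(\hat g_b^-+a)\ \text{ on }A(-7,1).
\]
Apply Lemma \ref{lem:avg} to the first expression in the variable $b$, for fixed $a$, and to the second in the variable $a$, for fixed $b$. The $w_n$-energy, set to $+\infty$ off $W^{1,p}$, is a Borel function on the space of continuous maps. So we may average over $\mathcal G^+\times\mathcal G^-$ by Tonelli's theorem. We find a pair $(a,b)$ for which $v\in W^{1,p}$ and, after the extension of Step 1,
\begin{equation}\label{eq:big}
\int_Bw_n(\nabla v)\le C\eta^{-md-L-m'M}(1+Y_n).
\end{equation}
Moreover $v=h$ on $A(10,32)$, and $|v|\le2^{16}$ on $B(0,2^{15})$.

\medskip\noindent\textbf{Step 4.} \emph{Shrinking the expensive part.} Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,2^{20}]$ and $\chi=0$ on $[2^{21},\infty)$. Put
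\[
\Xi(x)=2^{-\chi(|x|)/\eta}\,x,\qquad v^*=\Xi\circ v\circ\Xi^{-1}.
\]
Then $\Xi$ is a diffeomorphism and $v^*$ is again a filling of $h$. We have $\nabla\Xi(x)=2^{-\chi(|x|)/\eta}P(x)$, where $P(x)$ is symmetric with one eigenvalue in $[1,C/\eta]$ and the others equal to $1$.

On $A(15,32)$ we have $v=h$ and $\bigl|\chi(|h(x)|)-\chi(|x|)\bigr|\le C\eta$. Hence
\[
\nabla v^*(\Xi(x))=k(x)\,P(h(x))\,\nabla h(x)\,P(x)^{-1},\qquad C^{-1}\le k(x)\le C .
\]
By \eqref{eq:poly} and $\det\nabla\Xi\le C/\eta$, the energy of $v^*$ on the image of this annulus is at most $C\eta^{-2s-1-L}=C\eta^{1-M}$. On the image of $B(0,2^{15})$, the map $v^*$ is a copy of $v$ scaled by the factor $2^{-1/\eta}$. So \eqref{eq:big} gives
\[
\eta^MX_n(h)\le C\eta+C\,2^{-d/\eta}\eta^{M-md-L-m'M}(1+Y_n).
\]
For $\eta_0$ small, independently of $n$, the right side is at most $\frac14+\frac14(1+Y_n)$. Take the supremum over $\eta$ and $h$. Since $Y_n$ is finite, we conclude that $Y_n\le1$.

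\medskip\noindent\textbf{Step 5.} \emph{Removing the truncation.} Given $E$, choose $\eta\le\eta_0$ with $\eta^{-L}\ge E$, and put $X=2\eta^{-M}$. A map $h$ as in (b) belongs to $\mathcal F(\eta)$, so it has fillings $v_n$ with $\int_Bw_n(\nabla v_n)\le X$. A subsequence converges weakly in $W^{1,p}$ and uniformly to a filling $v$, and its gradients generate a Young measure $(\nu_x)$.

For each $j$, the function $\min\{w,j\}$ is bounded and continuous, so $\int_B\langle\nu_x,\min\{w,j\}\rangle\,dx\le X$. By monotone convergence, $\int_B\langle\nu_x,w\rangle\,dx\le X$. In particular $\nu_x(\Mp)=1$ for a.e.\ $x$. Since $p>d$, the minors of $\nabla v(x)$ are the $\nu_x$-averages of the minors. Thus $\det\nabla v>0$ a.e., and polyconvexity gives $w(\nabla v(x))\le\langle\nu_x,w\rangle$. This proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:cut}}

A deformation need not extend across a free boundary. We therefore push the transition layer into the body before cutting.

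Since $D$ is Lipschitz, there are $r_0>0$ and $\theta\in(0,1]$ with the following property. For each set of diameter at most $10r_0$, there is a unit vector $\xi$ such that
\begin{equation}\label{eq:inward}
B(x+t\xi,\theta t)\subset D\qquad\text{for all }x\in\overline D\text{ in the set and }0<t\le r_0 .
\end{equation}
We may assume $\ell\not\equiv0$. Put $\rho=\dist(\cdot,K)$ and $D'=D\cap\{\rho<\frac32\sup\ell\}$, and choose $\xi$ for $D'$. Define
\[
\Upsilon=\id+\tfrac1{10}\min\{(\rho-\ell/16)^+,\ \ell/16\}\,\xi .
\]
The map $\Upsilon-\id$ is $\frac18$-Lipschitz, so $\Upsilon$ is a bi-Lipschitz homeomorphism of $\R^d$. It equals $\id$ where $\rho\le\ell/16$, and $\id+\ell\xi/160$ where $\rho\ge\ell/8$. Put
\[
h'=\Upsilon^{-1}\circ h\circ\Upsilon\quad\text{on }\Upsilon^{-1}(D\cap U)\supset D' .
\]
Then $|h'-\id|\le C\eta\ell$, and $h'=h$ on $D\cap K$ if $\eta$ is small. By \eqref{eq:cuthyp},
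\begin{equation}\label{eq:hprime}
\int_{B(x,\ell(x)/8)\cap\Upsilon^{-1}(D)}w(\nabla h')\le CE\,\ell(x)^d\qquad(x\in N).
\end{equation}

We apply Lemma \ref{lem:red} to $h'$, with $\Psi=w$, the domain $D'$, the set $K'=\{\rho\le\ell/4\}$ and the scale $\ell'=\theta\ell/1000$. The corresponding layer $N'$ lies in $\{\ell/5<\rho<\ell/3\}\subset N$. Each ball $B_x=B(x,\ell'(x)/8)$ of that lemma lies in $\{\rho\ge\ell/8\}$. Hence, by \eqref{eq:inward},
\[
\Upsilon(B_x)\subset B\bigl(x+\ell(x)\xi/160,\ \ell'(x)/4\bigr)\subset D\cap U .
\]
So $h'$ is defined on all of $B_x$, and (i) holds with $C\eta$ and $CE$ in place of $\eta$ and $E$. For $\eta$ small in terms of $E$ and $D$, Proposition \ref{prop:fill}(b) gives (ii).

Extend the resulting map $v$ to $D$ by the identity. It equals $h$ on $D\cap K$ and $\id$ outside $K'\cup N'\subset K\cup N$, and $|v-\id|\le\ell$. Its energy on $(D\cap N')\setminus K'$ is at most $C|N|$. On $(D\cap K')\setminus K$ we have $v=h'$. By Vitali's lemma, this set is covered by balls $B(x,\ell(x)/8)\subset N$, centred in it, whose volumes add up to at most $C|N|$. So \eqref{eq:hprime} bounds the energy there by $CE|N|$. On the rest of $(D\cap N)\setminus K$ we have $\nabla v=\I$ a.e.

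The last assertion of the theorem follows in the same way from Proposition \ref{prop:fill}(a) and Remark \ref{rem:bounded}. \qed

\section{Appendix: Proofs of the technical lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:inv}]
The argument is that of \cite{B81}. Let $y\in U'$. All preimages of $y$ lie in $\overline{B(y,\eta)}$, and the linear homotopy to the identity shows that $\deg(h,B(y,2\eta),y)=1$. Since $p>d$ and $\det\nabla h>0$ a.e., almost every $y\in U'$ has exactly one preimage $g(y)$.

For $\phi\in C_c^\infty(U')$, the function $\phi\circ h$ has compact support in $U$. The area formula and the identity $\operatorname{div}\cof\nabla h=0$ give
\begin{align*}
\int g_i\,\partial_j\phi\,dy&=\int x_i\,(\cof\nabla h)_{jk}\,\partial_k(\phi\circ h)\,dx\\
&=-\int(\cof\nabla h)_{ji}\,\phi\circ h\,dx=-\int\bigl((\nabla h)^{-1}\bigr)_{ij}(g(y))\,\phi(y)\,dy .
\end{align*}
Thus $\nabla g=(\nabla h)^{-1}\circ g$. By the area formula and \eqref{eq:gauge}, $\int_{U'}w(\nabla g)\le C\int_Uw(\nabla h)$. So $g\in W^{1,p}(U')$, and we take its continuous representative. The identities $h\circ g=\id$ on $U'$ and $g\circ h=\id$ on $h^{-1}(U')$ hold almost everywhere, the second because preimages of null sets are null. By continuity they hold everywhere.
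\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:avg}]
The argument is that of \cite{CD}. For non-negative Borel functions $\phi_1$ and $\phi_2$, Tonelli's theorem gives
\begin{equation}\label{eq:ton}
\int_{B(0,\tau)}\int_U\phi_1(g(x)+b)\,\phi_2(x)\,dx\,db\le\int_{U'}\phi_1\int_U\phi_2 .
\end{equation}
Let $f_j$ be smooth maps converging to $f$ uniformly and in $W^{1,p}$ on a neighbourhood of $g(U)+B(0,\tau)$. Apply \eqref{eq:ton} there with $\phi_1=|\nabla f_j-\nabla f|^p$ and $\phi_2=|\nabla g|^p$. Along a subsequence, for a.e.\ $b$, we get $\nabla f_j(g+b)\nabla g\to\nabla f(g+b)\nabla g$ in $L^p(U)$. So $f(g+b)\in W^{1,p}(U)$ and the chain rule holds. The estimate follows from the submultiplicativity of $\Psi$ and \eqref{eq:ton} with $\phi_1=\Psi(\nabla f)$ and $\phi_2=\Psi(\nabla g)$.
\end{proof}

\end{document}
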